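\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bL{\mathbb{L}}
\def\bM{\mathbb{M}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cT{\mathcal{T}}
\def\OC{\mathcal{OC}}
\def\fuk{\mathcal{F}}
\def\bg{{\operatorname{big}}}
\def\sbc{{\operatorname{sbc}}}
\def\id{\mathrm{id}}
\def\ev{\mathrm{ev}}
\def\str{\mathsf{str}}
\def\rk{\operatorname{rk}}
\def\kos{/\!\!/}
\def\ot{\mathbin{\hat\otimes}}

\title{The cyclic open--closed map and Gromov--Witten invariants beyond the Calabi--Yau case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Ganatra and Sheridan proved that the cyclic open--closed map of a Calabi--Yau manifold is an isomorphism of polarized variations of semi-infinite Hodge structures when the relative Fukaya category has a smooth subcategory. They deduced that the category then determines the rational Gromov--Witten invariants. We extend both results to semipositive manifolds, and in particular to Fano manifolds. The smoothness condition is placed on the total space of the category, and the anticanonical class must be supported on the divisor with coefficients less than $1$. This bound is sharp. We need no hypothesis on the rank of Hochschild cohomology, no semisimplicity, and no knowledge of the closed--open map.
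\end{abstract}

\section{Introduction}

This paper concerns the problem of recovering the $A$-model variation of semi-infinite Hodge structure (VSHS) of a symplectic manifold $X$, and with it the rational Gromov--Witten invariants, from the Fukaya category.

Ganatra and Sheridan \cite{GS} construct the cyclic open--closed map for the big relative Fukaya category of a semipositive $X$, and prove that it is a morphism of polarized VSHS. Their isomorphism theorem \cite[Theorem 1.17]{GS} and their reconstruction of Gromov--Witten invariants \cite[Section 1.5]{GS}, which follows \cite{GPS}, are restricted to Calabi--Yau manifolds.

There are two obstacles when $c_1(X)\neq 0$. The first is that quantum cohomology can have non-trivial idempotents, so that a smooth subcategory may see only a summand of it \cite{Sanda}. The criterion of \cite{Ganatra} therefore includes a comparison of ranks with quantum cohomology. The second is that the categorical VSHS is formal in the equivariant parameter $u$. It splits along the same idempotents, and does not remember which sections are polynomial in $u$. For this reason the reconstruction results of Amorim--Tu and Hugtenburg \cite{AT,Hugtenburg}, which assume that quantum cohomology is semisimple, take the closed--open map as an additional input.

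We show that both obstacles disappear if one does not invert the Novikov variables of positive degree, and asks for the resulting family of categories to have smooth total space. In the Calabi--Yau case there are no such variables, and this is the hypothesis of \cite{GS}. The rest of the introduction sets up the category, states the results, and discusses their bearing on mirror symmetry.

\subsection{Graded relative Fukaya category}\label{sec:setup}

We work with the geometric data of \cite[Section 1.1]{GS}, for which the relative Fukaya category is constructed in \cite{PS,She25}. Thus $(X,\omega)$ is a compact symplectic $2n$-manifold, $W\subset X$ is a Liouville subdomain, thought of as the complement of a divisor $D$, and $V$ is a system of divisors in $X\setminus W$. The class $\kappa\in H^2(X,W;\mathbb{R})$ lifts $[\omega]$, and curves in the class $\beta$ are counted with weight $r^\beta$. We write $\Lambda$ for the Novikov field over $\C$ in the variable $T$, and $\Lambda_{\ge0}$ for the Novikov ring.

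The semipositivity assumption of \cite{GS} says that $c_1(X)$ has a lift of the form
\begin{equation}\label{eq:c1}
\tilde c_1=\sum_{j=1}^m a_j\,PD(V_j)\in H^2(X,W;\Q),\qquad a_j\in\Q_{>0},
\end{equation}
where $V_1,\ldots,V_m$ are among the components of $V$. We fix such a lift, and a rational trivialization of the canonical bundle of $W$ which gives rise to it. This determines a grading of the relative Fukaya category by $\Q\oplus\Z/2$, in which $r^\beta$ is even of degree $2\tilde c_1(\beta)$. `Degree' will always refer to the $\Q$-component. The Calabi--Yau case is the case $m=0$.

Let
\[S:=\Lambda[z_1,\ldots,z_m],\qquad |z_j|=2a_j,\]
and change coefficients by $r^\beta\mapsto T^{\kappa(\beta)}\prod_j z_j^{\beta\cdot V_j}$. We define $\fuk(X,D;S)^\sbc$ by the `small bounding cochain' construction of \cite[Section 2.1]{GS}, treating the $z_j$ in the way the bulk variables are treated there. Its objects are graded Lagrangian branes together with a bounding cochain over $\Lambda_{\ge 0}$ for the structure maps at $z=0$. It is a curved $A_\infty$ category with free morphism spaces of finite rank over $S$, and its curvature vanishes at $z=0$. If $\tilde c_1$ is a positive multiple of $\kappa$, then the structure maps at $z=0$ are those of the exact Fukaya category of $W$, and every graded brane is an object.

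Let $\cA\subset\fuk(X,D;S)^\sbc$ be a full subcategory. Its reduction $\cA_0$ at $z=0$ is an uncurved $\Lambda$-linear category, whose diagonal bimodule we denote by $\Delta_0$. There are Kodaira--Spencer classes
\[\theta_j:=[\partial\mu/\partial z_j]\in HH^{2-2a_j}(\cA),\]
which reduce to the first-order deformation classes in $HH^*(\cA_0)$. Hochschild cohomology classes act on all bimodules. We write $\Delta_0\kos(\theta_1,\ldots,\theta_m)$ for the Koszul object obtained from $\Delta_0$ by taking the cones of $\theta_1,\ldots,\theta_m$ in succession.

\begin{defn}\label{def:smooth}
The category $\cA$ has \emph{smooth total space} if the $\cA_0$-bimodule $\Delta_0\kos(\theta_1,\ldots,\theta_m)$ is perfect.
\end{defn}

For $m=0$ this is homological smoothness. In general it depends only on the first-order deformation of $\cA_0$, and $\cA_0$ itself is usually not smooth. The model is a flat morphism $Y\to\mathbb{A}^m$ with central fibre $Y_0$. There the Koszul object is the derived restriction of the diagonal of $Y$ to $Y_0\times Y_0$, which is perfect when $Y$ is smooth.

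To pass to a generic fibre, let $w_1,\ldots,w_m$ be the coprime positive integers proportional to $a_1,\ldots,a_m$. We substitute $z_j=s^{w_j}$, where $|s|=2a_j/w_j>0$. We denote the resulting $\Lambda[s]$-linear category by $\cA_s$, and set
\[\bL:=\Lambda[s^{\pm1}].\]
We call $\cA$ \emph{generically non-zero} if $HH^*(\cA_s)[s^{-1}]\neq0$.

Finally, let $t_i$ be the bulk variables dual to a homogeneous basis $\gamma_i$ of $H^*(X;\Q)$, and let $\cA^\bg$ be the bulk deformation of $\cA$. Take the $s$-adically completed non-unital Hochschild complex of $\cA_s$, invert $s$, and then adjoin $t$ and $u$ as power series variables. We denote the cohomology of the result, for the bulk-deformed cyclic differential, by $HC^-_*(\cA^\bg;\bL)$. The version without bulk variables is $HC^-_*(\cA;\bL)$.

\subsection{Main results}

When $m=0$ one should read $\Lambda$ for both $\Lambda[s]$ and $\bL$. The following theorems then reduce to those of \cite{GS}, so in the proofs we assume $m\ge1$.

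\begin{thm}\label{thm:iso}
Suppose that $X$ is connected and that $a_j<1$ for all $j$. Let $\cA\subset\fuk(X,D;S)^\sbc$ be a generically non-zero full subcategory with smooth total space. Then
\[\OC^{-,\bg}:HC^-_*(\cA^\bg;\bL)[-n]\to QH^*(X;\bL[[t]])[[u]]\]
is an isomorphism of polarized VSHS. The closed--open map $QH^*(X;\bL)\to HH^*(\cA_s)[s^{-1}]$ is also an isomorphism.
\end{thm}

Here the closed--open map is the first-order deformation class in the bulk directions. We prove Theorem \ref{thm:iso} in Section \ref{sec:iso}. Its hypotheses on $\cA$ make no reference to quantum cohomology, yet they force $\cA$ to see every eigenvalue of $c_1\star$. The use of the Mukai pairing in the proof is due to Ganatra and Sanda \cite{Ganatra,Sanda}, and shows that $\cA$ sees a summand. The main new step is to show that the complementary summand vanishes.

\begin{rem}
In algebro-geometric language, the inequalities $a_j<1$ say that the log Calabi--Yau pair $(X,\sum a_jV_j)$ is Kawamata log terminal. They constrain the divisor rather than $X$. For example, a Fano manifold satisfies them relative to a smooth member of $|-kK_X|$ with $k\ge2$. They cannot be weakened to $a_j\le1$, as the equator in $\mathbb{CP}^1$ shows (Appendix \ref{sec:sharp}).
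\end{rem}

For the next two results, let $(X,D,\cA)$ and $(X',D',\cA')$ both satisfy the hypotheses of Theorem \ref{thm:iso}, over the same graded ring $S$. Suppose that $\cA$ and $\cA'$ are Morita equivalent over $S$, in the sense of Section \ref{sec:morita}. We do not assume any compatibility with bulk deformations, Calabi--Yau structures, or closed--open maps. By Theorem \ref{thm:iso}, the equivalence induces an isomorphism
\[\Psi:QH^*(X;\bL)[[u]]\to QH^*(X';\bL)[[u]].\]

\begin{thm}\label{thm:poly}
The map $\Psi$ carries $QH^*(X;\bL)[u]$ onto $QH^*(X';\bL)[u]$. Thus $\cA$ determines the small quantum connection as an algebraic connection, and not merely its completion at $u=0$.
\end{thm}

We prove Theorem \ref{thm:poly} in Section \ref{sec:poly}, by characterizing the polynomial sections in terms of $\cA$ alone. The proof treats cyclic cohomology as a module over a Weyl algebra. This point of view on curved deformations comes from Pomerleano--Seidel \cite{PoS}, who applied it to the wrapped Fukaya category of the complement of a smooth anticanonical divisor.

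\begin{thm}\label{thm:gw}
Suppose in addition that some linear combination of $[\omega]$ and $c_1(X)$ has the Hard Lefschetz property, as is the case when $\omega$ is K\"ahler. Then there is an isomorphism of graded rings $g:H^*(X;\C)\to H^*(X';\C)$ which takes $[\omega]$ to $[\omega']$ and $c_1(X)$ to $c_1(X')$, and identifies the big quantum products:
\[g(x\star_t y)=g(x)\star_{g(t)}g(y).\]
Consequently, for $k\ge3$, and for classes $\beta$, $\beta'$ in complex homology which correspond under the transpose of $g$,
\[\frac{\langle x_1,\ldots,x_k\rangle^X_{0,\beta}}{\int_X\omega^n}=\frac{\langle gx_1,\ldots,gx_k\rangle^{X'}_{0,\beta'}}{\int_{X'}(\omega')^n}.\]
\end{thm}

Here the invariants of a non-integral class are zero by convention. We prove Theorem \ref{thm:gw} in Section \ref{sec:gw}. It says that $\cA$ and the volume of $X$ determine the rational Gromov--Witten invariants. The Hard Lefschetz property and the normalization by the volume enter just as they do in the Calabi--Yau case \cite[Section 1.5]{GS}, where the argument goes back to \cite{Barannikov,CIT,GPS}.

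\subsection{Implications for mirror symmetry of Fano varieties}

Homological mirror symmetry for a Fano variety is usually stated one eigenvalue of $c_1\star$ at a time. Our results show that, under the above hypotheses, the version over $S$ determines the enumerative geometry. If $\cA$ is Morita equivalent to a category of matrix factorizations over $S$, then that category determines all rational Gromov--Witten invariants of $X$, including those with primitive insertions. The procedure is a categorical counterpart of the construction of a Frobenius manifold from the Brieskorn lattice of a tame function \cite{DS}.

As an example, let $X\subset\mathbb{CP}^{N-1}$ be the Fermat hypersurface of degree $d$, where $3\le d\le N-1$, and let $D$ be its intersection with the coordinate hyperplanes. We may take $a_j=1-d/N$. Sheridan \cite{She11,She16} constructed a collection of Lagrangian spheres in $X\setminus D$, related it to matrix factorizations, and recovered from it the quantum relation satisfied by the hyperplane class. In Appendix \ref{sec:fermat} we deduce from his first-order computation that these spheres satisfy our hypotheses. They all lie over a single eigenvalue of $c_1\star$, but over $S$ they determine the whole big quantum cohomology.

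We leave two questions open. We do not prove that subcategories with smooth total space exist for every $X$, and we do not remove the Hard Lefschetz assumption from Theorem \ref{thm:gw}.

\section{Algebraic preliminaries}

Our conventions for curved $A_\infty$ categories are those of \cite[Section 2]{GS}. In particular, composable morphisms are written from left to right, and signs are given by the Koszul rule. Submodules, duals, products and completions are taken in the graded sense, and shifts by any element of $\Q\oplus\Z/2$ are allowed. Every graded $\bL$-module is free, and so is every graded submodule of a finite free $\bL[u]$-module.

\subsection{Completions}\label{sec:compl}

Let $R$ be a polynomial ring over $\Lambda$ in finitely many even variables of positive degree, such as $S$, $\Lambda[s]$ or $S[u]$. Given a graded vector space $U$ and a finitely generated graded $R$-module $E$, let $U\ot E$ be the module whose degree-$k$ part is $\prod_d U^{k-d}\otimes E^d$. This is an exact functor of $E$, and hence equals $(U\ot R)\otimes_RE$. In particular $U\ot R$ is flat as a graded module.

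A \emph{complete complex} is a module $U\ot R$ with an $R$-linear differential. Its \emph{reduction} is the complex $U$ obtained by setting the variables to zero. Its $R$-linear dual is the complete complex $U^\vee\ot R$.

\begin{lem}\label{lem:nak}
A chain map of complete complexes is a quasi-isomorphism if its reduction is. A complete complex has cohomology bounded below if its reduction does.
\end{lem}
\begin{proof}
Suppose that the reduction has no cohomology in degrees $\le k$. Then a cocycle of degree $k$ can be written as a coboundary order by order, because its coefficients have degree $\le k$. This proves the second claim. Applying it to a cone proves the first.
\end{proof}

An \emph{$R$-linear category} $\cC$ will mean a curved $A_\infty$ category with morphism spaces of the form $U\ot R$, whose reduction $\cC_0$ is uncurved and cohomologically unital. We call it \emph{finite} if each $U$ is finite-dimensional, and use the same word for bimodules.

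We write $C(\cC)$ for the completed Hochschild chain complex, $C^{nu}(\cC)$ for its non-unital version, and $CC^*(\cC)$ for the Hochschild cochain complex. All three are complete complexes. By Lemma \ref{lem:nak}, the inclusion $C(\cC)\to C^{nu}(\cC)$ and its dual are quasi-isomorphisms. The graded commutative ring $HH^*(\cC)$ acts on $H(C(\cC)^\vee)$ by the transpose of the cap product.

\subsection{Koszul objects}

We write $a,b,a',\ldots$ for strings of composable morphisms, possibly empty. A Hochschild cochain $\xi$ defines a pre-endomorphism of any bimodule $N$, by
\[\xi_N(a,x,b):=\sum_{a=a'a''a'''}\mu_N(a',\xi(a''),a''',x,b).\]
The bimodule relations say that $\xi\mapsto\xi_N$ is a chain map. For a cocycle $\xi$ we set $N\kos\xi:=\mathrm{Cone}(\xi_N)$, which is finite if $N$ is. Over $\cC_0$, this construction induces the usual central action of $HH^*(\cC_0)$ on the derived category of bimodules.

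In the next two lemmas, $\cC$ is a finite $S$-linear category with smooth total space.

\begin{lem}\label{lem:powers}
The bimodule $\Delta_0\kos(\theta_1^k,\ldots,\theta_m^k)$ is perfect for every $k\ge1$.
\end{lem}
\begin{proof}
It is quasi-isomorphic to the tensor product over $\cC_0$ of the bimodules $\Delta_0\kos\theta_j^k$. By the octahedral axiom, each of these is an iterated extension of shifts of $\Delta_0\kos\theta_j$. The tensor product is therefore an iterated extension of shifts of $\Delta_0\kos(\theta_1,\ldots,\theta_m)$.
\end{proof}

The following is an analogue of Gulliksen's finiteness theorem for complete intersections \cite{Gulliksen}.

\begin{lem}\label{lem:fg}
If $a_j<1$ for all $j$, then $H(C(\cC)^\vee)$ is finitely generated over the polynomial ring $S[\theta_1,\ldots,\theta_m]$. Moreover $H(C(\cC_0)^\vee)$ is bounded below.
\end{lem}
\begin{proof}
Let $E_j$ be the Hochschild homology of $\cC_0$ with coefficients in $\Delta_0\kos(\theta_1,\ldots,\theta_j)$, graded cohomologically. There are long exact sequences of $\Lambda[\theta]$-modules
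\[\cdots\to E_{j-1}\xrightarrow{\theta_j}E_{j-1}\to E_j\to\cdots.\]
The space $E_m$ is finite-dimensional, because its coefficient bimodule is perfect and $\cC_0$ is finite.

The action of $\theta_j$ on $E_{j-1}$ is locally nilpotent. Indeed, on the chain level it preserves the finite-dimensional subcomplex of chains of bounded length on a given finite set of objects, and it has degree $2-2a_j>0$.

Suppose that $E_j$ is bounded above. Then $\theta_j$ is injective on $E_{j-1}$ in all sufficiently high degrees, so $E_{j-1}$ vanishes in those degrees. By descending induction, each $E_j^\vee$ is bounded below. Also $E_{j-1}^\vee/\theta_jE_{j-1}^\vee$ embeds in a shift of $E_j^\vee$. The graded Nakayama lemma now shows, again by descending induction, that $E_0^\vee=H(C(\cC_0)^\vee)$ is finitely generated over $\Lambda[\theta]$.

Next let $G_j$ be the cohomology of $C(\cC)^\vee/(z_1,\ldots,z_j)$, so that $G_m=E_0^\vee$. Each $G_j$ is bounded below by Lemma \ref{lem:nak}, and $G_{j-1}/z_jG_{j-1}$ embeds in $G_j$. The same induction shows that $G_0$ is finitely generated over $S[\theta]$.
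\end{proof}

\subsection{Pairings}

Shklyarov proved that the Mukai pairing of a smooth and proper category is non-degenerate \cite{Shklyarov}. We need a version for curved categories and completed complexes.

\begin{prop}\label{prop:mukai}
Let $\cC$ be a finite $\Lambda[s]$-linear category. Let $\xi_1,\ldots,\xi_m\in HH^*(\cC)$ be even homogeneous classes which are annihilated by a power of $s$. Suppose that the Koszul object of their reductions, $\Delta_0\kos(\xi_1,\ldots,\xi_m)$, is perfect. Then the map $C(\cC)\to C(\cC)^\vee$ given by the Mukai pairing becomes a quasi-isomorphism after inverting $s$.
\end{prop}

The idea is to extend the pairing to coefficients in a finite bimodule, and then argue one cone at a time. We normalize shifts so that all structure maps have degree $1$, and those of the diagonal bimodule $\Delta$ are the $\mu^k$. Tensor products of bimodules are completed bar tensor products over $\cC$. We write $C(N)$ for the completed Hochschild complex with coefficients in $N$.

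Let $U,U'$ be bimodules and let $N$ be a finite bimodule. For a pre-morphism $f:U\otimes N\otimes U'\to N$, define a pairing of $C(U)$ with $C(U')$ by
\[\tau(f)(p[a],q[b]):=\sum_{a=a'a'',\ b=b'b''}\str\bigl(x\mapsto f(a'',p,a',x,b'',q,b')\bigr).\]

\begin{lem}
The map $\tau$ is a chain map.
\end{lem}
\begin{proof}
Apply $\tau$ to the differential of $f$. The terms involving a structure map of $\cC$, $U$ or $U'$ are exactly those obtained by composing $\tau(f)$ with the two Hochschild differentials. The remaining terms involve $\mu_N$. They are indexed by splittings $a=a'a''a'''$ and $b=b'b''b'''$, and for each splitting there are two of them, the supertraces of
\begin{align*}
x&\mapsto\mu_N\bigl(a'',f(a''',p,a',x,b''',q,b'),b''\bigr),\\
x&\mapsto f\bigl(a''',p,a',\mu_N(a'',x,b''),b''',q,b'\bigr).
\end{align*}
These are the two composites of the same pair of maps between free modules of finite rank. They occur with the signs of a supercommutator, so they cancel.
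\end{proof}

Let $N^L(K,K')$ be the space of pre-morphisms of left modules $N(-,K)\to\Delta(-,K')$. Tensor--hom adjunction identifies pre-morphisms $N\otimes U'\to\Delta$ with pre-morphisms $U'\to N^L$. We give $N^L$ its usual bimodule structure, for which this is an isomorphism of complexes. The identity of $N^L$ corresponds to a closed morphism $\ev:N\otimes N^L\to\Delta$, whose only non-zero components are $(a,x,g)\mapsto g(a,x)$. There is also the closed morphism $\lambda_N:N\otimes\Delta\to N$ which applies $\mu_N$ to all of its inputs. Hence $\tau(\lambda_N\circ(\id\otimes\ev))$ is a chain map
\[\Theta_N:C(N)\to C(N^L)^\vee.\]
Explicitly,
\begin{equation}\label{eq:Theta}
\Theta_N(p[a])(g[b])=\sum_{a=a'a''a'''}\str\bigl(x\mapsto\mu_N(a''',p,a',g(a'',x),b)\bigr).
\end{equation}

Both $C(N)$ and $C(N^L)^\vee$ are covariant functors of $N$, with respect to all closed morphisms. By \eqref{eq:Theta} and cyclicity of the supertrace, $\Theta_N$ commutes with \emph{strict} morphisms. In particular, for any closed $f:N\to N'$, the strict sequence
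\begin{equation}\label{eq:cone}
0\to N'\to\mathrm{Cone}(f)\to N[1-|f|]\to0
\end{equation}
gives a morphism of short exact sequences of complexes.

\begin{lem}\label{lem:perfect}
If $N$ is a finite bimodule whose reduction is perfect, then $\Theta_N$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
By Lemma \ref{lem:nak} we may work over $\cC_0$. Let $\cT$ be the class of finite $\cC_0$-bimodules $N$ for which $\Theta_N$ is a quasi-isomorphism. If $N$ is acyclic, the length filtrations show that $C(N)$, $N^L$ and $C(N^L)$ are acyclic, so $N\in\cT$. By \eqref{eq:cone}, $\cT$ is therefore closed under cones and quasi-isomorphisms. It is also closed under shifts. It is closed under homotopy retracts, because the complement of a finite retract is a cone, and hence finite. So it is enough to treat a Yoneda bimodule
\[N(K,K')=hom(K,K_0)\otimes hom(K_1,K').\]

By the Yoneda lemma, $C(N)\simeq hom(K_1,K_0)$. Every class is represented by a length-zero chain $e\otimes y$, where $e$ represents the unit of $K_0$ and $y\in hom(K_1,K_0)$ is a cocycle. Similarly $N^L(K,K')\simeq hom(K_1,K)^\vee\otimes hom(K_0,K')$, so $C(N^L)\simeq hom(K_1,K_0)^\vee$. Every class is represented by a length-zero chain $g_\eta$, where $\eta\in hom(K_1,K_0)^\vee$ is a cocycle and $g_\eta$ is the strict module map $x_1\otimes x_2\mapsto\pm\eta(x_2)x_1$. Now \eqref{eq:Theta} gives
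\begin{align*}
\Theta_N(e\otimes y)(g_\eta)&=\str\bigl(x_1\otimes x_2\mapsto\pm\eta(x_2)\,e\otimes\mu^2(y,x_1)\bigr)\\
&=\pm\eta(\mu^2(y,e))=\pm\eta(y).
\end{align*}
This pairing is perfect on cohomology.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mukai}]
Choose cocycles representing the $\xi_j$, and set $N_0=\Delta$ and $N_j=N_{j-1}\kos\xi_j$. We show by descending induction that $\Theta_{N_j}[s^{-1}]$ is a quasi-isomorphism. For $j=m$ this is Lemma \ref{lem:perfect}.

For the inductive step, note that $s^k\xi_j$ is exact for some $k$. Hence $s^k\cdot\id$ extends from $N_{j-1}$ to a closed morphism $N_j\to N_{j-1}$. After inverting $s$, the two long exact sequences associated to \eqref{eq:cone} therefore break into short exact sequences. The middle map between them is an isomorphism, so the first map is injective and the last is surjective. Both of these are induced by $\Theta_{N_{j-1}}$, up to shift. This completes the induction.

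It remains to compare $\Theta_\Delta$ with the Mukai pairing. Let $Y:\Delta\to\Delta^L$ be adjoint to $\lambda_\Delta$. Its reduction is a quasi-isomorphism by the Yoneda lemma, so it induces a quasi-isomorphism $C(\Delta^L)^\vee\to C(\Delta)^\vee$. The composite with $\Theta_\Delta$ is the pairing
\[(p[a],q[b])\mapsto\sum\str\bigl(x\mapsto\mu(a''',p,a',\mu(a'',x,b''',q,b'),b'')\bigr).\]
Up to the sign coming from our normalization of shifts, this is the definition of the Mukai pairing in \cite[Section 2.4]{GS}.
\end{proof}

\subsection{Connections}\label{sec:conn}

For an $S$-linear category $\cC$, let $M(\cC)$ be its cyclic cohomology, that is, the cohomology of the $S[u]$-linear dual of the cyclic complex $C^{nu}(\cC)[[u]]$. The Getzler--Gauss--Manin connection $u\nabla$ \cite[Section 2.6]{GS} induces operators on it,
\[(\cD_j\phi)(\alpha):=u\,\partial_{z_j}(\phi(\alpha))-\phi(u\nabla_{\partial_{z_j}}\alpha).\]
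It is important that these are defined for $\partial_{z_j}$ and not only for $z_j\partial_{z_j}$. They commute with $u$, and satisfy $[\cD_j,z_i]=u\delta_{ij}$. On the submodule
\[M(\cC)/uM(\cC)\subset H(C(\cC)^\vee),\]
the operator $\cD_j$ acts as $\theta_j$, up to a universal sign which we absorb into $\theta_j$.

Define $M(\cC_s)$ in the same way over $\Lambda[s]$, and put $\bM(\cC):=M(\cC_s)[s^{-1}]$. This carries an operator $\cD$ associated to $s\partial_s$. Write $[z^{-1}]$ for the inversion of all the $z_j$. The specialization map $M(\cC)[z^{-1}]\to\bM(\cC)$ intertwines $\sum_jw_jz_j\cD_j$ with $\cD$.

\begin{defn}
A submodule $E\subset M(\cC)[z^{-1}]$ is \emph{coherent} if it is finitely generated over $S[z^{-1},u]$ and preserved by the $\cD_j$. We denote by $E_s\subset\bM(\cC)$ the $\bL[u]$-span of its specialization.
\end{defn}

Finiteness of $\bM(\cC)/u\bM(\cC)$ does not by itself bound the size of $\bM(\cC)$, because $u$-divisible elements can appear when $s$ is inverted. The next result excludes this for coherent submodules. Its proof adapts the additivity of characteristic cycles of $D$-modules.

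\begin{prop}\label{prop:rank}
Let $\cC$ be a finite $S$-linear category with smooth total space, with all $a_j<1$. Suppose that each $z_j\theta_j$ satisfies a monic polynomial equation over $S$. Then for every coherent submodule $E$,
\[\rk_{\bL[u]}E_s\le\rk_{\bL}H(C(\cC_s)^\vee)[s^{-1}].\]
\end{prop}
\begin{proof}
Write $M=M(\cC)$. We prove in turn the three inequalities
\[\rk E_s\le\rk E\le\rk_SH(C(\cC)^\vee)\le\rk_\bL H(C(\cC_s)^\vee)[s^{-1}].\]

\emph{First inequality.} The module $E[u^{-1}]$ over $\Lambda[z^{\pm1},u^{\pm1}]$ has a connection along each $z_j\partial_{z_j}$. If $\Phi$ is a presentation matrix, then lifting the connection to the free modules gives $z_j\partial_{z_j}\Phi=\Phi A-A'\Phi$ for some matrices $A,A'$. The Fitting ideals are therefore preserved by all $z_j\partial_{z_j}$. They are also homogeneous, so they are spanned by monomials, and each is either zero or the unit ideal. Hence all fibres of $E[u^{-1}]$ have dimension $\rk E$. Since $E_s$ is a quotient of the base change of $E$ to $\bL[u]$, the inequality follows.

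\emph{Second inequality.} By Lemmas \ref{lem:nak} and \ref{lem:fg}, $M$ is bounded below and $M/uM$ is finitely generated over $S[\theta]$. Thus the $u$-adic filtration of $M$ is finite in each degree, and its associated graded is a Noetherian $S[\theta,u]$-module. It follows that $M$ satisfies the ascending chain condition on $S[u]$-submodules preserved by the $\cD_j$.

Let $Q$ be the quotient of $M$ by the preimage of $E$, and let $Q'\subset Q$ be its $u$-power torsion. The kernels of the powers of $u$ on $Q$ are preserved by the $\cD_j$, so $Q'$ is killed by a single power of $u$.

Now tensor with the fraction field $F$ of $S$. The space $M_F/u$ has dimension at most $\rk_SH(C(\cC)^\vee)$, which is finite by Lemma \ref{lem:fg} and the monic equations. It surjects onto $Q_F/u$. Since $Q/Q'$ has no $u$-torsion, $Q'_F/u$ embeds in $Q_F/u$. Hence $Q'_F$ is finite-dimensional, and
\[\dim\ker(u|Q_F)=\dim Q'_F/u\le\dim Q_F/u.\]
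The exact sequence
\[\ker(u|Q_F)\to E_F/u\to M_F/u\to Q_F/u\to0\]
now gives $\rk E\le\dim E_F/u\le\dim M_F/u$.

\emph{Third inequality.} As the $w_j$ are coprime, we can write $S[z^{-1}]=\bL[y_1^{\pm1},\ldots,y_{m-1}^{\pm1}]$, where the $y_i$ are monomials of degree zero and specialization sets $y_i=1$. Let $R_i$ be the quotient of this ring by $(y_1-1,\ldots,y_i-1)$, and let $H_i:=H(C(\cC)^\vee\otimes_SR_i)$. By Section \ref{sec:compl}, we have $H_{m-1}=H(C(\cC_s)^\vee)[s^{-1}]$, and there are long exact sequences
\[\cdots\to H_{i-1}\xrightarrow{y_i-1}H_{i-1}\to H_i\to\cdots.\]
The module $H_0$ is finitely generated over $R_0$, by Lemma \ref{lem:fg} and the monic equations. Hence each $H_i$ is finitely generated, and
\[\rk_{R_{i-1}}H_{i-1}\le\rk_{R_i}\bigl(H_{i-1}/(y_i-1)\bigr)\le\rk_{R_i}H_i.\qedhere\]
\end{proof}

\subsection{Morita equivalences and deformations}\label{sec:morita}

Consider a curved $A_\infty$ functor $F:\cC\to\cC'$ of $R$-linear categories, whose curvature has vanishing reduction. We call it a \emph{Morita equivalence} if its reduction is cohomologically full and faithful, with split-generating image. Two categories are \emph{Morita equivalent} if they are connected by a zigzag of such functors.

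By Morita invariance over a field and Lemma \ref{lem:nak}, a Morita equivalence induces quasi-isomorphisms of Hochschild and cyclic complexes and of their duals. It also induces quasi-isomorphisms
\begin{equation}\label{eq:cochains}
CC^*(\cC)\xrightarrow{F_*}CC^*(\cC,F^*\cC')\xleftarrow{F^*}CC^*(\cC').
\end{equation}
The map of cyclic complexes induced by any functor commutes with the Getzler--Gauss--Manin connection up to homotopy. This is \cite[Lemma 3.26 and Theorem 3.32]{She20}, in the filtered form used in \cite[Lemmas 2.5 and 2.14]{GS}.

Now let $\cC$ be $\Lambda[s]$-linear. A \emph{deformation} of $\cC$ over $\bL[[t]]$ is a solution $\mu+\sum_{\alpha\neq0}t^\alpha\mu_\alpha$ of the curved $A_\infty$ equations, of the correct degree, with $\mu_\alpha\in CC^*(\cC)[s^{-1}]$. Its cyclic complex is $C^{nu}(\cC)[s^{-1}][[t,u]]$. Deformations of functors are defined in the same way. All the usual formulae converge, since only finitely many factors with a pole in $s$ contribute to each monomial in $t$. A deformation is \emph{versal} if its linear terms represent an $\bL$-basis of $HH^*(\cC)[s^{-1}]$.

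\begin{lem}\label{lem:versal}
Let $\cC$ and $\cC'$ be Morita equivalent $\Lambda[s]$-linear categories, with versal deformations over $\bL[[t]]$ and $\bL[[t']]$. After an invertible graded substitution $t'=\psi(t)$ with $\psi(0)=0$, their cyclic complexes are connected by a zigzag of quasi-isomorphisms. These commute up to homotopy with the connection in the $t$-directions, and reduce at $t=0$ to the zigzag induced by the Morita equivalence.
\end{lem}
\begin{proof}
We use the standard obstruction theory, with $s$ inverted throughout. Consider one functor $F:\cC_1\to\cC_2$ of the zigzag. Suppose that deformations $(\mu_1,\mu_2,F)$ satisfy the two $A_\infty$ equations and the functor equation in orders less than $k$ in $t$. The errors in order $k$ form a cocycle in the cone of
\[(-F_*,F^*):CC^*(\cC_1)\oplus CC^*(\cC_2)\to CC^*(\cC_1,F^*\cC_2).\]
Modifying the triple in order $k$ changes this cocycle by the corresponding coboundary. If $\mu_1$ is a prescribed deformation, the cocycle lies in the cone of $F^*$. That cone is acyclic by \eqref{eq:cochains}, so we can remove the error by modifying $\mu_2$ and $F$. The same argument applies if $\mu_2$ is prescribed. The equation in order one shows that one deformation is versal if the other is.

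We can therefore transport the deformation of $\cC'$ along the zigzag. This leaves two versal deformations $\mu(t)$ and $\mu'(t')$ of $\cC$. We construct $\psi$, and a functor from $\mu(t)$ to $\mu'(\psi(t))$ deforming the identity, order by order. The error in the functor equation in order $k$ is a Hochschild cocycle. By versality of $\mu'$ we can make it exact by modifying $\psi$ in order $k$, and we then remove it by modifying the functor. Versality of both deformations implies that the linear part of $\psi$ is invertible.

All the resulting functors induce quasi-isomorphisms of cyclic complexes, since they do so modulo $(t,u)$.
\end{proof}

\section{Recollection of the cyclic open--closed map}

We collect the Floer-theoretic input to our proofs. Write $H:=H^*(X;\C)$ and $h:=\dim H$, and let $\langle-,-\rangle$ be the integration pairing.

\begin{thm}[Ganatra--Sheridan]\label{thm:GS}
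For any full subcategory $\cA\subset\fuk(X,D;S)^\sbc$, there is an $S[[t,u]]$-linear chain map of degree $n$,
\[\OC^{-,\bg}:C^{nu}(\cA)[[t,u]]\to H\otimes S[[t,u]],\]
whose source carries the bulk-deformed cyclic differential. It has the following properties.
\begin{enumerate}[(1)]
\item\label{it:pair} Up to homotopy and the sign $(-1)^{n(n+1)/2}$, it carries the higher residue pairing to the sesquilinear extension of $\langle-,-\rangle$.
\item\label{it:conn} Up to homotopy, it carries the operators $u\nabla$ along $T\partial_T$, $z_j\partial_{z_j}$ and $\partial_{t_i}$ to
\[uT\partial_T-[\omega]\star,\qquad uz_j\partial_{z_j}-PD(V_j)\star,\qquad u\partial_{t_i}-\gamma_i\star.\]
\item\label{it:cy} Let $\OC$ be its reduction at $t=u=0$, and put $\varphi:=\langle\OC(-),1\rangle$. Then $\xi\mapsto\xi\cdot\varphi$ is a quasi-isomorphism from $CC^*(\cA)$ to a shift of $C(\cA)^\vee$, and likewise for $\cA_s$.
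\end{enumerate}
\end{thm}
\begin{proof}
Over the universal coefficient ring, with no Calabi--Yau assumption, the chain map is \cite[Corollary 5.3]{GS} and the homotopies are \cite[Corollaries 6.2 and 6.5, Theorem 7.10]{GS}. We change coefficients as in Section \ref{sec:setup}, and replace the Morse complex by its cohomology. Connections are pulled back using \cite[Lemma 2.11]{GS}: writing $\kappa=\sum_q\kappa_qPD(V_q)$, we send $d\log r_q$ to $\kappa_q\,d\log T$, plus $d\log z_j$ if $V_q=V_j$. We then insert the small bounding cochains using \cite[Lemmas 2.5, 2.6 and 2.14]{GS}, and invert $T$, exactly as is done there.

By Lemma \ref{lem:nak}, property \eqref{it:cy} can be checked at $z=0$. There it follows from the weak proper Calabi--Yau structure of \cite[Theorem 4.1 and Lemma 4.2]{GS}, as in \cite[Theorem 1.10 and Corollary 1.11]{GS}.
\end{proof}

These maps and homotopies specialize to $\Lambda[s]$, and extend to the complex in which $s$ is inverted before $t$ and $u$ are adjoined. So the map in Theorem \ref{thm:iso} is defined, and respects pairings and connections.

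We will mostly use its transpose at $t=0$. Extending $\langle-,-\rangle$ bilinearly in $u$, define
\[P^-:H\otimes S[u]\to M(\cA),\qquad P^-(x):=\langle\OC^-(-),x\rangle.\]
Let $P:H\otimes S\to H(C(\cA)^\vee)$ be its reduction at $u=0$, so that $P(1)=[\varphi]$. Property \eqref{it:conn} and the Frobenius property of $\star$ give
\begin{equation}\label{eq:flat}
z_j\cD_j\,P^-(x)=P^-\bigl(uz_j\partial_{z_j}x+PD(V_j)\star x\bigr).
\end{equation}
In particular
\[E^X:=P^-(H\otimes S[z^{-1},u])\]
is a coherent submodule. At $u=0$, property \eqref{it:conn} gives
\begin{equation}\label{eq:module}
P(PD(V_j)\star x)=z_j\theta_j\cdot P(x),\qquad P(\gamma_i\star x)=\pm[\partial_{t_i}\mu|_{t=0}]\cdot P(x).
\end{equation}
We denote the specializations of $P^-$ and $P$ to $\bL$ by
\[P_s^-:H\otimes\bL[u]\to\bM(\cA),\qquad P_s:H\otimes\bL\to H(C(\cA_s)^\vee)[s^{-1}].\]
The first of these intertwines $\cD$ with the operator
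\[\cD^X:=us\partial_s+c\,\star,\qquad c:=\sum_jw_jPD(V_j)=\frac{2}{|s|}\,c_1(X).\]

\section{Cyclic open--closed map is an isomorphism}\label{sec:iso}

This section proves Theorem \ref{thm:iso}, whose hypotheses are in force throughout.

\subsection{The open--closed map sees a summand}

\begin{lem}\label{lem:nondeg}
Each $z_j\theta_j$ satisfies a monic polynomial equation over $S$. The Mukai pairing of $\cA_s$ induces a quasi-isomorphism $C(\cA_s)[s^{-1}]\to C(\cA_s)^\vee[s^{-1}]$.
\end{lem}
\begin{proof}
The endomorphism $PD(V_j)\star$ of $H\otimes S$ has degree $2$. Its characteristic polynomial is therefore $x^h+\sum_{k=1}^hp_{jk}x^{h-k}$, with $p_{jk}\in S$ of degree $2k$. By the Cayley--Hamilton theorem and \eqref{eq:module}, the class
\[(z_j\theta_j)^{h+1}+\sum_{k=1}^hp_{jk}\,(z_j\theta_j)^{h+1-k}\in HH^*(\cA)\]
annihilates $[\varphi]$. It vanishes by Theorem \ref{thm:GS}\eqref{it:cy}, which proves the first claim.

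Now specialize to $\Lambda[s]$. Then $p_{jk}$ becomes a monomial in $s$ of degree $2k$, whereas $z_j^k=s^{kw_j}$ has degree $2ka_j<2k$. Hence $s^{-kw_j}p_{jk}\in s\Lambda[s]$. So
\[\xi_j:=\theta_j^{h+1}+\sum_{k=1}^hs^{-kw_j}p_{jk}\,\theta_j^{h+1-k}\]
is a well-defined class in $HH^*(\cA_s)$. It is annihilated by $s^{(h+1)w_j}$, and reduces to $\theta_j^{h+1}$ at $s=0$. The second claim now follows from Lemma \ref{lem:powers} and Proposition \ref{prop:mukai}.
\end{proof}

\begin{lem}\label{lem:summand}
The composite $P_s\circ\OC$ is an isomorphism on $H(C(\cA_s))[s^{-1}]$. The kernel $I$ of $P_s$ is an ideal of $QH^*(X;\bL)$ on which the pairing is non-degenerate. The module $\bM(\cA)$ has no $u$-torsion, and
\[\bM(\cA)/u\bM(\cA)=H(C(\cA_s)^\vee)[s^{-1}]\cong QH^*(X;\bL)/I.\]
\end{lem}
\begin{proof}
By Theorem \ref{thm:GS}\eqref{it:pair}, $P_s\circ\OC$ agrees up to sign with the map induced by the Mukai pairing. So it is an isomorphism by Lemma \ref{lem:nondeg}. It follows that $P_s$ is surjective and that $H\otimes\bL=\mathrm{im}(\OC)\oplus I$. The two summands are orthogonal by the definition of $P_s$, so the pairing is non-degenerate on each. The submodule $I$ is an ideal by \eqref{eq:module}.

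Finally, consider the long exact sequence
\[\cdots\to\bM(\cA)\xrightarrow{u}\bM(\cA)\to H(C(\cA_s)^\vee)[s^{-1}]\to\cdots.\]
The second map is surjective, because $P_s$ factors through it. This gives the remaining claims.
\end{proof}

\subsection{The polynomial quantum connection does not split}

\begin{lem}\label{lem:unit}
Let $f\in\bL[u]$ be homogeneous and not divisible by $u$. If $f$ divides $us\partial_sf$, then $f$ is a unit.
\end{lem}
\begin{proof}
Since $f$ is prime to $u$, we have $s\partial_sf=\lambda f$ for some $\lambda\in\bL[u]$. Comparing degrees in $u$ shows that $\lambda\in\bL$. As $\lambda$ has degree zero, it lies in $\Lambda$. Hence only one power of $s$ occurs in $f$. By homogeneity only one power of $u$ occurs, and it must be $u^0$.
\end{proof}

\begin{prop}\label{prop:indec}
Let $I\subset QH^*(X;\bL)$ be an ideal on which the pairing is non-degenerate. Suppose that $\cK\subset H\otimes\bL[u]$ is a submodule preserved by $\cD^X$, and that setting $u=0$ maps $\cK/u\cK$ isomorphically onto $I$. Then $I$ is zero or the whole ring.
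\end{prop}
\begin{proof}
The sesquilinear pairing $(x,y):=\langle x(u),y(-u)\rangle$ satisfies
\[us\partial_s(x,y)=(\cD^Xx,y)-(x,\cD^Xy).\]
Let $G$ be its Gram matrix in a homogeneous basis of $\cK$. Since $\cD^X$ preserves $\cK$, we have $us\partial_sG=AG-GA'$ for some matrices $A,A'$ over $\bL[u]$. Thus $\det G$ divides $us\partial_s\det G$. It is non-zero at $u=0$, so it is a unit by Lemma \ref{lem:unit}. Therefore
\[H\otimes\bL[u]=\cK\oplus\cK^\perp,\]
and $\cD^X$ preserves both summands.

Suppose that $\cK\neq0$, and let $\Pi$ be the projection onto $\cK$. It has degree zero, and satisfies $us\partial_s\Pi+[c\,\star,\Pi]=0$. Let $s^k\Pi_k$ be its term of lowest order in $s$. The quantum product has no pole at $s=0$, so
\[uk\,\Pi_k+[(c\,\star)|_{s=0},\Pi_k]=0.\]
Since $\Pi_k$ is a non-zero \emph{polynomial} in $u$, comparing the highest powers of $u$ gives $k=0$. So $\Pi$ has no pole at $s=0$.

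At $u=0$, the map $\Pi$ is the projection onto the ideal $I$ along the ideal $I^\perp$. It is therefore multiplication by the idempotent $e=\Pi|_{u=0}(1)$. We have shown that $e$ lies in the degree-zero part of $H\otimes\Lambda[s]$. That part is $\Lambda\cdot1$, because $|s|>0$ and $X$ is connected. Hence $e=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Let $I=\ker P_s$ and $\cK=\ker P_s^-$. The submodule $\cK$ is preserved by $\cD^X$. As $\bM(\cA)$ has no $u$-torsion, $\cK/u\cK$ embeds in $H\otimes\bL$, and its image lies in $I$.

The image of $P^-_s$ is $E^X_s$. Proposition \ref{prop:rank} applies by Lemma \ref{lem:nondeg}, and together with Lemma \ref{lem:summand} it gives
\[h-\rk\cK=\rk E_s^X\le h-\rk I.\]
Hence $\cK/u\cK=I$. By Proposition \ref{prop:indec}, $I$ is zero or the whole ring. In the second case $HH^*(\cA_s)[s^{-1}]$ would vanish, by Lemma \ref{lem:summand} and Theorem \ref{thm:GS}\eqref{it:cy}, contrary to hypothesis.

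So $P_s$ is an isomorphism, and by Lemma \ref{lem:summand} so is $\OC$ after inverting $s$. The $(t,u)$-adic filtrations are complete, so $\OC^{-,\bg}$ and its version at $t=0$ are isomorphisms too. They respect pairings and connections by Theorem \ref{thm:GS}. Finally, \eqref{eq:module} with $x=1$ and Theorem \ref{thm:GS}\eqref{it:cy} identify the closed--open map with $P_s$, up to signs.
\end{proof}

\section{Cyclic open--closed map respects polynomial structures}\label{sec:poly}

We now describe the polynomial sections of the quantum connection categorically, and deduce Theorem \ref{thm:poly}.

\begin{prop}\label{prop:lattice}
Under the hypotheses of Theorem \ref{thm:iso}, the map $P_s^-$ is an isomorphism from $H\otimes\bL[u]$ onto
\[\sum_{E\ \mathrm{coherent}}E_s\ \subset\ \bM(\cA).\]
\end{prop}
\begin{proof}
We have just shown that $P^-_s$ is injective, with image $E^X_s$, and that $E^X_s/u\to\bM(\cA)/u$ is an isomorphism. Since $\bM(\cA)$ has no $u$-torsion, the snake lemma shows that $\bM(\cA)/E^X_s$ has none either.

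Let $E$ be coherent. Then so is $E+E^X$, and Proposition \ref{prop:rank} gives $\rk(E_s+E^X_s)\le h=\rk E^X_s$. Therefore
\[Q:=(E_s+E^X_s)/E^X_s\]
is a finitely generated torsion $\bL[u]$-module without $u$-torsion. Its annihilator is generated by a homogeneous element $f$ which is not divisible by $u$. The operator $\cD$ acts on $Q$, so $[\cD,f]=us\partial_sf$ also annihilates $Q$. By Lemma \ref{lem:unit}, $f$ is a unit. Thus $Q=0$, which means that $E_s\subset E_s^X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The Morita equivalence induces an isomorphism $M(\cA')\cong M(\cA)$ which commutes with the $\cD_j$, and so preserves coherent submodules. It also induces a compatible isomorphism $\bM(\cA')\cong\bM(\cA)$. By Proposition \ref{prop:lattice}, the latter restricts to an isomorphism
\[G:H'\otimes\bL[u]\to H\otimes\bL[u],\qquad H':=H^*(X';\C).\]
There is an evaluation pairing $\bM(\cA)\otimes HC_*^-(\cA;\bL)\to\bL[[u]]$, and the maps induced by a functor on its two factors are adjoint. By the definition of $P^-$, this gives $\langle\Psi x,x'\rangle=\langle x,Gx'\rangle$ for the $u$-bilinear pairings. So $\Psi$ is the transpose of $G$, and both it and its inverse are polynomial in $u$.
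\end{proof}

\section{Recovering the Gromov--Witten invariants}\label{sec:gw}

This section proves Theorem \ref{thm:gw}. We first show that $\Psi$ is constant, and then extend this statement over the bulk parameters.

\begin{lem}\label{lem:constant}
The map $\Psi$ is induced by a degree-preserving $\C$-linear isomorphism $H\to H'$. This isomorphism intertwines cup product by $[\omega]$ and $c_1(X)$ with cup product by $[\omega']$ and $c_1(X')$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:GS}\eqref{it:conn} and Section \ref{sec:morita}, we have
\begin{align}
uT\partial_T\Psi&=([\omega']\star)\,\Psi-\Psi\,([\omega]\star),\label{eq:T}\\
us\partial_s\Psi&=(c'\star)\,\Psi-\Psi\,(c\,\star).\label{eq:s}
\end{align}
Expand $\Psi=\sum_kT^k\Psi_k$, where the real exponents $k$ tend to $+\infty$. By Theorem \ref{thm:poly}, each $\Psi_k$ has entries in $\C[s^{\pm1},u]$. The quantum product equals the cup product plus terms of positive order in $T$. So the lowest term of \eqref{eq:T} reads
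\[uk\,\Psi_k=([\omega']\cup)\,\Psi_k-\Psi_k\,([\omega]\cup).\]
Comparing the highest powers of $u$ shows that the lowest exponent is $k=0$, and hence that $\Psi_0$ intertwines $[\omega]\cup$ with $[\omega']\cup$. The same reasoning applies to $\Psi^{-1}$, so $\Psi_0$ is invertible.

Next take the coefficient of $T^0$ in \eqref{eq:s}, and apply the same comparison to each power of $s$. We find that $\Psi_0$ is independent of $s$, and intertwines $c\,\cup$ with $c'\cup$.

Write $\Psi_0=\sum_{i\ge0}u^iR_i$, with $R_i:H\to H'$. Then $R_0$ is a homogeneous isomorphism. It has degree zero, because both $H$ and $H'$ begin in degree zero. For $i>0$, the endomorphism $R_0^{-1}R_i$ has degree $-2i$, and commutes with cup product by a class which has the Hard Lefschetz property. That class is the raising operator of an $\mathfrak{sl}_2$-action on $H$, for which the weight of an endomorphism is its degree. A highest weight vector in the finite-dimensional representation $\mathrm{End}(H)$ has non-negative weight. Hence $R_i=0$ for $i>0$.

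Finally, suppose that $\Psi_k\ne0$ for some $k>0$, and take the smallest such $k$. The coefficient of $T^k$ in \eqref{eq:T} shows that
\[uk\,\Psi_k-([\omega']\cup)\,\Psi_k+\Psi_k\,([\omega]\cup)\]
is independent of $u$. This is impossible, since $\Psi_k$ is a non-zero polynomial in $u$. So $\Psi=R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gw}]
By the last statement of Theorem \ref{thm:iso}, the bulk deformations of $\cA_s$ and $\cA'_s$ are versal. Combining Lemma \ref{lem:versal} with Theorem \ref{thm:iso}, we obtain a substitution $t'=\psi(t)$ and an isomorphism
\[\Psi^\bg:H\otimes\bL[[t,u]]\to H'\otimes\bL[[t,u]].\]
It respects the connections in the $t$-directions, and equals $\Psi=R_0$ at $t=0$. Regard $t=\sum t_i\gamma_i$ and $\psi(t)$ as cohomology classes, and let $\varepsilon=\sum t_i\partial_{t_i}$. Then
\begin{equation}\label{eq:big}
u\,\varepsilon(\Psi^\bg)=\bigl(\varepsilon(\psi)\star_{\psi(t)}\bigr)\Psi^\bg-\Psi^\bg\,(t\,\star_t).
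\end{equation}
Both multiplication operators are independent of $u$, and vanish at $t=0$.

Let $\Psi^{(k)}$ be the part of $\Psi^\bg$ of order $k$ in $t$. Let $k\ge1$, and suppose that $\Psi^{(l)}=0$ for $0<l<k$. Then \eqref{eq:big} shows that $uk\Psi^{(k)}$ is independent of $u$, so $\Psi^{(k)}=0$. By induction, $\Psi^\bg=R_0$.

Rescale $R_0$ to obtain a map $g$ with $g(1)=1$. Compatibility with the connection along $\partial_{t_i}$ now says that
\[g(\gamma_i\star_ty)=(\partial_{t_i}\psi)\star_{\psi(t)}g(y).\]
Taking $y=1$ gives $\partial_{t_i}\psi=g(\gamma_i)$, so $\psi(t)=g(t)$. Hence $g$ identifies the big quantum products. Taking the coefficient of $T^0$ shows that it preserves cup products. It preserves the symplectic and first Chern classes by Lemma \ref{lem:constant}.

Since $g$ is graded and $g([\omega]^n)=[\omega']^n$, it scales the integration pairing by the ratio of the volumes. The third derivatives of the two Gromov--Witten potentials therefore agree up to this ratio. By the divisor axiom, a class $\beta$ contributes to them through the exponential $e^{\beta\cdot t}$ in the variables dual to $H^2$. Only finitely many classes contribute to each power of $T$, and distinct exponentials are linearly independent. So the invariants agree class by class.
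\end{proof}

\begin{rem}
Smoothness of the total space and the inequalities $a_j<1$ were used only through the non-degeneracy in Lemma \ref{lem:nondeg} and the bound in Proposition \ref{prop:rank}. That bound also holds whenever $\bM(\cA)$ is finitely generated over $\bL[u]$, because then $\rk\bM(\cA)\le\rk_\bL\bM(\cA)/u$. So in all three theorems, these two hypotheses may be replaced by non-degeneracy of the Mukai pairing together with finite generation of $\bM(\cA)$. The latter condition is the categorical analogue of tameness of a Landau--Ginzburg potential.
\end{rem}

\appendix

\section{Examples}

The examples below rely on the Floer-theoretic computations quoted in them. They are not used in the proofs of the main results.

\subsection{Fermat hypersurfaces}\label{sec:fermat}

Let $X\subset\mathbb{CP}^{N-1}$ be the Fermat hypersurface of degree $d$, with $3\le d\le N-1$, so that $n=N-2\ge2$. Let $V_1,\ldots,V_N$ represent the classes of the coordinate hyperplane sections, and take $a_j=1-d/N$. Let $\cA$ consist of the lifts to $X\setminus D$ of the immersed sphere in the pair of pants constructed in \cite{She11}. These lifts are embedded spheres.

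We take as input the computation of \cite[Section 7]{She16}. It was made in the version of the relative Fukaya category used in that paper. We need only its first-order part, which counts discs meeting $D$ at most once and involves no sphere bubbles. Let $\Gamma$ be the group of $N$-tuples of $d$th roots of unity with product $1$. Then $\cA_0$ is equivalent to the category of $\Gamma$-equivariant matrix factorizations of $-x_1\cdots x_N$ formed by the twists of the stabilized origin. Under this equivalence, $\theta_j$ reduces to a non-zero multiple of $x_j^d$.

The Koszul object of Definition \ref{def:smooth} is therefore represented by the equivariant diagonal kernel, restricted to the subscheme $\{x_1^d=\cdots=x_N^d=0\}$. This is a $\Gamma\times\Gamma$-equivariant sheaf of finite length, supported at the origin. It is an iterated extension of twists of the skyscraper sheaf, and these represent Yoneda bimodules. So $\cA$ has smooth total space.

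To see that $\cA$ is generically non-zero, pass to a strictly unital model of $\cA_s$ whose reduction is minimal. The endomorphisms of each sphere have generators in degrees $0$ and $n\ge2$. The curvature has degree $2$ and is divisible by $s$, so it is a multiple of the unit. Projection to length zero is then a chain map on normalized Hochschild cochains. If $HH^*(\cA_s)[s^{-1}]$ vanished, then for each object $L$ the element $s^ke_L$ would lie in the image of $\mu^1$ for some $k$.

The morphism spaces of the minimal model are the $\Gamma$-isotypic components of the exterior algebra on $N$ generators. As $d\ge3$, the component containing any one generator has rank one. Let $y$ span such a morphism space, with source $L$. Then $\mu^1$ vanishes on this space by parity. The $A_\infty$ relations give $s^ky=\pm\mu^2(s^ke_L,y)=0$, a contradiction. Hence Theorems \ref{thm:iso}, \ref{thm:poly} and \ref{thm:gw} apply to $\cA$.

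\subsection{The bound on the coefficients is sharp}\label{sec:sharp}

Let $X=\mathbb{CP}^1$ and $D=\{0,\infty\}$, with $a_1=a_2=1$. Choose the primitive of $\omega$ so that the equator is exact, and let $\cA$ consist of the equator. Then $\cA_0$ is an exterior algebra on one generator of degree $1$, and $HH^0(\cA_0)=\Lambda[[x]]$. The deformation is given by the potential $T^A(z_1e^x+z_2e^{-x})$, where $A$ is the area of a hemisphere \cite{ChoOh}.

The reductions of $\theta_1$ and $\theta_2$ are invertible. So the Koszul object is acyclic, and $\cA$ has smooth total space. On the other hand,
\[HH^*(\cA_s)[s^{-1}]\cong\bL\otimes\Lambda[[x]]/(e^x-e^{-x})\cong\bL.\]
Thus $\cA$ is generically non-zero, but its Hochschild cohomology has rank one, while quantum cohomology has rank two. Theorem \ref{thm:iso} therefore fails if $a_j=1$ is allowed.

\end{document}
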